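\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\spe}{\mathrm{sp}}
\DeclareMathOperator{\DA}{DA}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{On the weight-monodromy conjecture and the $\ell$-adic regulator on $K_1$}
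\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $\ell$-adic weight-monodromy conjecture, for all smooth proper varieties over $p$-adic fields, follows from the surjectivity of the regulator on $K_1$ of varieties over number fields, as predicted by Bloch and Kato. Out of a putative counterexample we build a global Galois cohomology class, and we use the weight structure on motives over the residue field to show that it does not come from $K$-theory.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a prime $\ell$ and put $\Lambda=\bar\Q_\ell$. For a variety $X$ over a field, we write $H^i(X)$ for its geometric \'etale cohomology with coefficients in $\Lambda$. Let $K$ be a finite extension of $\Q_p$, with $p\neq\ell$ and residue field $k=\mathbb{F}_q$. If $X$ is smooth and proper over $K$, then $H^i(X)$ carries a nilpotent monodromy operator $N$, and a filtration by the weights of a lift of the geometric Frobenius $\Fr$. A representation with these structures is \emph{quasi-pure of weight $i$} if $N^j\colon\gr_{i+j}\to\gr_{i-j}$ is bijective for all $j\geq0$.

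\begin{conj}[{\cite{Del71}}]\label{wmc}
For every smooth proper variety $X$ over $K$, the representation $H^i(X)$ is quasi-pure of weight $i$.
\end{conj}

The analogue in equal characteristic is a theorem of Deligne \cite{Del80}. In mixed characteristic, the conjecture is known for surfaces \cite{RZ,dJ}, for $p$-adically uniformized varieties \cite{Ito}, and for complete intersections in toric varieties \cite{Sch} and in abelian varieties \cite{Wear}. Binda, Kato and Vezzani \cite{BKV} proved the $p$-adic version for complete intersections in toric varieties by motivic methods. Recent additions are hyper-K\"ahler varieties \cite{IZ} and degenerations whose log special fiber lifts to characteristic zero \cite{Nak}. The conjecture is open in every dimension $\geq3$.

This paper concerns arbitrary varieties, and its main consequence is conditional: \emph{we do not prove Conjecture~\ref{wmc}, nor any new unconditional case of it}. We prove that it follows from a standard existence statement in algebraic $K$-theory.

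For a smooth variety $T$ over a field $L$ of characteristic zero, let $K_1(T)^{(n+1)}_\Lambda$ be the motivic cohomology group $H^{2n+1}_{\mathcal M}(T,\Q(n+1))\otimes\Lambda$. We call an element $z$ \emph{geometrically trivial} if its class in $H^{2n+1}(T)(n+1)$ is zero. The Hochschild--Serre spectral sequence then gives its regulator
\[
\reg(z)\in H^1(L,H^{2n}(T)(n+1)).
\]
If $T$ is projective and $L$ is a number field, every $z$ is geometrically trivial for weight reasons.

\begin{conj}[{part of \cite[Conjecture 5.3]{BK}}]\label{bk}
For every smooth projective variety $Y$ over a number field $F$ and every $n$, each class in $H^1_g(F,H^{2n}(Y)(n+1))$ is the regulator of an element of $K_1(Y)^{(n+1)}_\Lambda$.
\end{conj}

All we need to know about the group $H^1_g$ is that it contains the classes that are unramified at almost all places and zero at the places above $\ell$.

\begin{thm}[{Theorem~\ref{thm:main}}]\label{intro:main}
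Suppose that Conjecture~\ref{wmc} fails for some variety over a finite extension of $\Q_p$. Then there are a number field $F$, a place $v\mid p$, a smooth projective variety $Y$ over $F$, and a class
\[
y\in H^1(F,H^{2n}(Y)(n+1)),
\]
unramified at almost all places and zero at all places above $\ell$, whose restriction to $F_v$ is not the regulator of any geometrically trivial element of $K_1(Y_{F_v})^{(n+1)}_\Lambda$.

In particular, Conjecture~\ref{bk} for the prime $\ell$ implies Conjecture~\ref{wmc} for all smooth proper varieties over all $p$-adic fields with $p\neq\ell$.
\end{thm}

To place this statement, we first recall how Conjecture~\ref{wmc} has been related to other conjectures.

\subsection{Review of earlier implications}
M.~Saito \cite{Sai} deduced Conjecture~\ref{wmc} from the standard conjectures for the strata of a semistable fiber. His argument rests on the positivity of intersection forms. There are also global routes. An eigenvalue of $\Fr$ of excessive weight on $\ker N$ gives a pole of a local Euler factor in the region where the rest of the Euler product converges. This is the idea of Deligne's proof in equal characteristic, and over a number field such a pole contradicts the expected properties of $L$-functions. After suitable twists it also gives a nonzero local $H^2$, against Jannsen's vanishing conjecture \cite{Jan}.

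These hypotheses assert that something is positive, holomorphic or zero. Conjecture~\ref{bk} only asserts that there are enough elements in $K_1$. It has been studied mainly for $n=1$, in connection with torsion in Chow groups (see \cite{SS}). Our proof has three steps.
\begin{enumerate}
\item[(A)] We show that, for a certain class of global representations $\mcV$, every local class in $H^1(F_v,\mcV(1))$ comes from a global class that is zero above $\ell$.
\item[(B)] Out of a counterexample, we build such a $\mcV$ with a nonzero \emph{unramified} class at $v$.
\item[(C)] We show that, after tensoring $\mcV$ with a suitable auxiliary factor, some unramified class is not a regulator.
\end{enumerate}

\subsection{From local to global classes}
Step (A) is the subject of Section~\ref{sec:adj}. By Poitou--Tate duality the obstruction is a Selmer group of weight zero, whose vanishing is unknown. We work with tensor products of representations of the form $\End(W)$, which we call \emph{of adjoint type}. For these, the obstruction can be removed by allowing ramification at auxiliary primes. This device is borrowed from Flach \cite{Fla}, Taylor--Wiles \cite{TW} and Ramakrishna \cite{Ram}.

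\subsection{Lifting primitive cohomology}
In Step (B) we must adjust Frobenius eigenvalues at $v$ while staying within the class of adjoint type. For this we prove the following in Section~\ref{sec:lift}, with no liftability assumption on the variety.

\begin{prop}[{see Proposition~\ref{prop:lift}}]
Let $P\neq0$ be the primitive middle cohomology of a smooth projective variety of odd dimension $d$ over a finite field. Up to a finite extension, $P$ is a direct summand of the restriction to a decomposition group of a global Galois representation $W$ whose monodromy group contains $\Sp(W)$, and which is a direct summand of $H^d$ of a smooth projective variety over a number field.
\end{prop}

Only an affine open subset is lifted, as in the construction of the motivic Monsky--Washnitzer functor used in \cite{BKV}.

\subsection{A motivic obstruction}
If Frobenius were known to be semisimple on the cohomology of varieties over finite fields, Step (C) would be a routine weight argument, since a nonzero unramified class is an extension on which $\Fr$ has a Jordan block. In Section~\ref{sec:obs} we avoid this assumption. We use Bondarko's weight structure \cite{Bon11,Bon14,Heb}, which was applied to monodromy operators in \cite[Appendix A]{BKV} and \cite{BGV}. It shows that the unramified regulators of a given variety die in a fixed finite-dimensional Frobenius module. If semisimplicity fails anywhere, then arbitrarily long Jordan blocks occur in geometry. After tensoring with a long block, no nonzero class can die in this way.

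\subsection{Remarks on the main theorem}
The three steps are assembled in Section~\ref{sec:proof}. We use neither the injectivity of the regulator, nor the vanishing of any Selmer group, nor the semisimplicity of any local or global Galois representation. The case $\ell=p$ is not treated.

Asakura and Saito showed that the analogue of Conjecture~\ref{bk} over a $p$-adic field is false for some varieties with transcendental moduli. They asked whether it holds for those defined over a number field \cite[Section 3]{AS}. By Theorem~\ref{intro:main}, a positive answer for $K_1$ in all weights would also imply Conjecture~\ref{wmc}.

\section{Representations of adjoint type}\label{sec:adj}
In this section we introduce the global representations that we use. We show that they embed in the cohomology of a variety, and that their local classes globalize.

\begin{notation}
We let $F$ be a number field with a place $v\mid p$. We put $K=F_v$, with ring of integers $\mcO_K$, inertia group $I$ and residue field $k=\mathbb F_q$. To \emph{enlarge $F$} means to replace it by a finite extension, and $v$ by a place above it. All representations are finite-dimensional, continuous, and defined over a finite extension of $\Q_\ell$.
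\end{notation}

\begin{dfn}\label{dfn:adj}
A representation $\mcV$ of $G_F$ is \emph{of adjoint type} if
\[
\mcV=\End(W_1)\otimes\cdots\otimes\End(W_t),
\]
where each $W_j$ is an irreducible subquotient of a cohomology group of a smooth projective $F$-variety, and the Zariski closure of the image of $G_F$ in $\mathrm{GL}(\bigoplus W_j)$ is connected.
\end{dfn}

Each $W_j$ then stays irreducible on open subgroups. Hence this class is stable under enlarging $F$, and it is stable under tensor products up to enlarging $F$.

\subsection{Embedding in cohomology}
\begin{lemma}\label{lem:det}
Let $S$ be a subquotient of $H^i(X)$, with $X$ smooth and projective over $F$.
\begin{enumerate}
\item A lift of $\Fr$ at $v$ acts on $\det S$ by a Weil number of weight $i\cdot\dim S$.
\item After enlarging $F$, each of $(\det S)^{\pm1}$ is a direct summand of a Tate twist of a cohomology group of an abelian variety over $F$.
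\end{enumerate}
\end{lemma}
\begin{proof}
The character $\det S$ is Hodge--Tate at the places above $\ell$ \cite{Fal}. It is therefore locally algebraic, and it comes from an algebraic Hecke character \cite[Chapter III]{Ser68}. Such a character has the same weight at all finite places, and this weight is $i\cdot\dim S$ at the places of good reduction. This gives (1). Every algebraic Hecke character is realized, after a finite extension, in the cohomology of a CM abelian variety \cite[Chapter I, Theorem 4.1]{Scha}. This gives (2).
\end{proof}

\begin{prop}\label{prop:embed}
Let $\mcV$ be of adjoint type. After enlarging $F$, there is an injection $\mcV\hookrightarrow H^{2n}(Y)(n)$ for some smooth projective $Y$ over $F$ and some $n$.
\end{prop}
\begin{proof}
By the K\"unneth formula we may assume $\mcV=\End(W)$. Write $W=S'/S$ with $S\subset S'\subset H=H^i(X)$, and put $a=\dim S$ and $b=\dim H/S'$. Wedge product gives injections
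\[
\det S\otimes W\hookrightarrow\textstyle\bigwedge^{a+1}H,\qquad
\det(H/S')^{-1}\otimes W^\vee\hookrightarrow\textstyle\bigwedge^{b+1}H^\vee.
\]
By Poincar\'e duality, the K\"unneth formula and Lemma~\ref{lem:det}(2), we obtain an injection of $W\otimes W^\vee$ into some $H^j(Y)(n)$. Comparing weights at a place of good reduction gives $j=2n$.
\end{proof}

\subsection{Globalization of local classes}
For a finite set of places $\Sigma$, we let $G_\Sigma$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$.

\begin{lemma}\label{lem:cheb}
Let $\mcV$ be of adjoint type and unramified outside $\Sigma$. For each nonzero $c\in H^1(G_\Sigma,\mcV)$ there is a finite place $w\notin\Sigma$ such that the restriction of $c$ to $F_w$ is nonzero.
\end{lemma}
\begin{proof}
Let $G$ be the connected group of Definition~\ref{dfn:adj}. It is reductive, since it has a faithful semisimple representation. By Schur's lemma its center acts trivially on $\mcV$. So $\mcV$ is a sum of irreducible representations with highest weights in the root lattice, and each of these has a nonzero space of weight zero. We may project $c$ to one such summand $\mcV_0$, so that it remains nonzero. Every semisimple element of $G$ has the eigenvalue $1$ on $\mcV_0$, hence by density so does every element.

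A cocycle representing $c$ gives a homomorphism $G_F\to\mcV_0\rtimes G$. Let $G'$ be the Zariski closure of its image. Then $G'\cap\mcV_0$ is a $G$-stable subspace. If it were zero, $G'$ would be the graph of an algebraic cocycle of the reductive group $G$, and $c$ would vanish. Hence $G'=\mcV_0\rtimes G$.

The pairs $(x,g)$ such that $g-1$ has the largest possible rank on $\mcV_0$ and $x\notin(g-1)\mcV_0$ form a Zariski open subset of $G'$. It is nonempty, since $g-1$ is never surjective. By Chebotarev's theorem it contains the image of a Frobenius element at some $w\notin\Sigma$. The restriction of $c$ to $F_w$ is then nonzero.
\end{proof}

\begin{prop}\label{prop:glob}
Let $\mcV$ be of adjoint type. Every class in $H^1(K,\mcV(1))$ is the restriction of a class in $H^1(F,\mcV(1))$ that is unramified at almost all places and zero at all places above $\ell$.
\end{prop}
\begin{proof}
Let $\Sigma$ consist of $v$, the places above $\ell$ and $\infty$, and the places where $\mcV$ is ramified. The space $H^1(G_\Sigma,\mcV)$ is finite-dimensional. By Lemma~\ref{lem:cheb} there is a finite set $Q$, disjoint from $\Sigma$, such that this space injects into $\bigoplus_{w\in Q}H^1(F_w,\mcV)$. A class that is zero at $Q$ is unramified at $Q$, so the map
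\[
H^1(G_{\Sigma\cup Q},\mcV)\to\bigoplus_{w\in Q}H^1(F_w,\mcV)
\]
is injective as well. Since $\mcV$ is self-dual, the Poitou--Tate sequence \cite[8.6.10]{NSW} gives an exact sequence
\[
H^1(G_{\Sigma\cup Q},\mcV(1))\to\bigoplus_{w\in\Sigma\cup Q}H^1(F_w,\mcV(1))\to H^1(G_{\Sigma\cup Q},\mcV)^\vee.
\]
By local duality and the injectivity above, the second map is already surjective on the summands indexed by $Q$. Therefore any family of local classes indexed by $\Sigma$ can be completed at $Q$ to an element of the kernel, and so comes from a global class. We apply this to the given class at $v$ and to zero at the other places of $\Sigma$.
\end{proof}

\section{Lifting primitive cohomology to a number field}\label{sec:lift}
The aim of this section is to make Frobenius modules from characteristic $p$ appear in global representations with large monodromy. We keep track of the geometry, as it is needed in Section~\ref{sec:obs}.

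\subsection{Primitive cohomology}
Let $Z$ be a smooth projective geometrically connected variety of dimension $d$ over $k$. Let $D$ be a smooth hyperplane section and $U=Z\setminus D$. We put
\[
P(Z)=\ker\bigl(H^d(Z)\to H^d(D)\bigr).
\]
By the Lefschetz theorems \cite[4.1]{Del80}, we have $H^d(Z)=P(Z)\oplus H^{d-2}(Z)(-1)$, the second summand is the image of the Gysin map of $D$, and $P(Z)^\vee\cong P(Z)(d)$.

\begin{lemma}\label{lem:split}
There are $\Fr$-equivariant maps $\iota\colon P(Z)\to H^d_c(U)$ and $\pi\colon H^d(U)\to P(Z)$ whose composite through the natural map $H^d_c(U)\to H^d(U)$ is the identity.
\end{lemma}
\begin{proof}
The map $H^d_c(U)\to H^d(Z)$ has image $P(Z)$, and its kernel is a quotient of $H^{d-1}(D)$, which has weight $d-1$. The map $P(Z)\to H^d(U)$ is injective, and its cokernel embeds in $H^{d-1}(D)(-1)$, which has weight $d+1$. We split both maps by the weight decomposition.
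\end{proof}

\begin{lemma}\label{lem:odd}
Let $Z_0$ be smooth and projective over $k$. After a finite extension of $k$, the space $H^w(Z_0)$ embeds in a direct sum of spaces $P(Z)\otimes\Lambda(-t/2)$, with $Z$ of odd dimension and $t$ an integer. Here $\Fr$ acts on $\Lambda(-t/2)$ by $q^{t/2}$.
\end{lemma}
\begin{proof}
By the hard Lefschetz theorem we may assume $w\leq\dim Z_0$. By the weak Lefschetz theorem we may then assume $w=\dim Z_0$. Induction on $w$ reduces us to $P(Z_0)$. If $w$ is even, take a supersingular elliptic curve $E$ with $H^1(E)=\Lambda(-1/2)^{\oplus2}$. Then $P(Z_0)\otimes H^1(E)\subset P(Z_0\times E)$ for a product polarization.
\end{proof}

\subsection{The lift}
If $\mcU$ is smooth over $\mcO_K$ with special fiber $U$, then local acyclicity gives a $G_K$-equivariant morphism
\[
\spe\colon R\Gamma(\mcU_{\bar K},\Lambda)\cong R\Gamma(\mcU_{\mcO_{\bar K}},\Lambda)\to R\Gamma(U_{\bar k},\Lambda).
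\]
It is compatible with cup products and with pullbacks along morphisms of smooth $\mcO_K$-schemes.

\begin{prop}\label{prop:lift}
Let $Z$ and $U$ be as above, with $d$ odd and $P=P(Z)\neq0$. After enlarging $F$, there exist
\begin{enumerate}
\item a smooth projective variety $X'$ over $F$, and a direct summand $W$ of $H^d(X')$ that is irreducible on every open subgroup of $G_F$ and satisfies $W^\vee\cong W(d)$;
\item a smooth $\mcO_K$-scheme $\mcU$ with special fiber $U$, and two morphisms $g_0,g_1\colon\mcU_K\to X'_K$;
\item a $G_K$-equivariant map $\sigma\colon P\to W$ such that $\pi\circ\spe\circ(g_0^*-g_1^*)\circ\sigma$ is the identity of $P$.
\end{enumerate}
\end{prop}
\begin{proof}
The scheme $U$ is smooth and affine, so it lifts to the henselization of the local ring of $F$ at $v$ \cite[Th\'eor\`eme 6]{Elk}. After enlarging $F$, it lifts to a smooth affine scheme $\mcY$ over the local ring itself, and we may take $\mcY_F$ geometrically connected. We resolve a projective closure of $\mcY_F$ by blow-ups centered at infinity. This gives a smooth projective compactification $\bar Y$, a very ample line bundle $L$ on it, and a section $s$ of $L$ with no zeros on $\mcY_F$.

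Consider the hyperplane sections
\[
X'=\{f_0t_0^2+f_1t_0t_1+f_2t_1^2=0\}\subset\bar Y\times\PP^1,\qquad f_0,f_1,f_2\in H^0(\bar Y,L).
\]
When $X'$ is smooth we have $H^d(X')=H^d(\bar Y\times\PP^1)\oplus W$, where $W$ is the vanishing cohomology. The cup product is nondegenerate on $W$. As $d$ is odd, the geometric monodromy of the family is Zariski dense in $\Sp(W)$ by the theorem of Kazhdan--Margulis \cite[Th\'eor\`eme 5.10]{Del74}. For $(f_0,f_1,f_2)$ outside a thin set, the image of $G_F$ on $W$ contains the geometric monodromy group \cite[10.6]{Ser89}. The complement of a thin set is $v$-adically dense \cite[3.5]{Ser92}. We choose in it a point so close to $(0,s,0)$ that the functions $a_j=f_j/s$ are regular on $\mcY$ and reduce to $(0,1,0)$ on $U$. This proves (1), provided $W\neq0$, which will follow from (3).

Let $\mcX$ be the zero locus of $a_0t_0^2+a_1t_0t_1+a_2t_1^2$ in the projective line over the open subscheme of $\mcY_{\mcO_K}$ where $a_1^2-4a_0a_2$ is invertible. It is a finite \'etale double cover of this open subscheme, also for $p=2$. Its generic fiber is open in $X'_K$. Its special fiber is the disjoint union of two copies $U_0,U_1$ of $U$, given by $t_0=0$ and $t_1=0$. We put $\mcU=\mcX\setminus U_1$. We let $g_0$ be the inclusion of $\mcU_K$ into $X'_K$, and $g_1$ its composite with the covering involution. This gives (2). Put $\rho_j=\spe\circ g_j^*$, so that $\rho_j$ is the specialization to $U_j$.

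The maps $\rho_0$ and $\rho_1$ agree on $H^d(\bar Y\times\PP^1)$. Indeed, $g_0$ and $g_1$ have the same projection to $\bar Y$, and both $\rho_j$ kill the class of $\mcO_{\PP^1}(1)$, as this bundle extends to $\mcX$ and is trivial on $U_0$ and $U_1$.

Glue $X'_K$ and $\mcX$ along $\mcX_K$, and apply Nagata's compactification theorem. We obtain a proper $\mcO_K$-scheme $\bar\mcX$ with generic fiber $X'_K$, containing $\mcX$ as an open subscheme. By proper base change we have a $G_K$-equivariant map
\[
\sigma'\colon P\xrightarrow{\iota}H^d_c(U_0)\to H^d(\bar\mcX_{\bar k})\cong H^d(\bar\mcX_{\mcO_{\bar K}})\to H^d(X'_K).
\]
Then $\pi\rho_0\sigma'$ is the identity by Lemma~\ref{lem:split}, and $\rho_1\sigma'=0$ because $U_0$ and $U_1$ are disjoint. We let $\sigma$ be the component of $\sigma'$ in $W$. Since $\rho_0-\rho_1$ kills the other component, (3) follows.
\end{proof}

\section{A motivic obstruction for unramified classes}\label{sec:obs}
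We now show that certain unramified classes are never regulators. This section is local. We recall that for a representation $V$ of $G_K$, the \emph{unramified} classes in $H^1(K,V)$ are those that vanish on $I$. They form a subspace functorially isomorphic to the space of coinvariants $(V^I)_{\Fr}$. We let $J_s$ be the unramified representation of dimension $s$ on which $\Fr$ acts by a single unipotent Jordan block, and we let $j_s$ be a cyclic vector of it.

\begin{lemma}\label{lem:jordan}
Let $B$ be a finite-dimensional representation of $G_k$, and let $A\subset B$ be the generalized eigenspace of $\Fr$ for the eigenvalue $1$. If $(\Fr-1)^s=0$ on $A$, then $a\mapsto a\otimes j_s$ induces an isomorphism $A\cong(B\otimes J_s)_{\Fr}$.
\end{lemma}
\begin{proof}
Identify $J_s$ with $\Lambda[T^{\pm1}]/(T-1)^s$, where $\Fr$ acts by $T^{-1}$ and $j_s=1$. Letting $T$ act on $B$ by $\Fr$, we get $(B\otimes J_s)_{\Fr}=B\otimes_{\Lambda[T^{\pm1}]}J_s=B/(\Fr-1)^sB\cong A$.
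\end{proof}

We write $\DA(S)$ for the category of constructible \'etale motives with rational coefficients over a scheme $S$ of finite type over $\mcO_K$. We use the following facts.
\begin{enumerate}
\item[(M1)] These categories are stable under the six operations and compute the motivic cohomology of regular schemes. There is an $\ell$-adic realization $R$ commuting with the six operations, which induces the \'etale cycle class \cite{Ayo,CD16,CD19}.
\item[(M2)] For $S$ of finite type over $k$, the category $\DA(S)$ has a bounded weight structure. In particular, there are no nonzero maps from weights $\leq0$ to weights $\geq1$. The shift $[1]$ raises weights by one. The twist $(m)[2m]$ and smooth pullbacks preserve weights. The unit has weight $0$ if $S$ is smooth \cite{Bon14,Heb}.
\item[(M3)] The objects of weight $0$ in $\DA(k)$ are the Chow motives \cite{Bon11}. Hence, by \cite{Del74}, if $C$ has weights $\geq a$ (resp.\ $\leq a$), then $\Fr$ has weights $\geq a$ (resp.\ $\leq a$) on $H^0(RC)$.
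\end{enumerate}

\begin{prop}\label{prop:obs}
Let $Y$ be smooth and projective over $K$, and put $V=H^{2n}(Y)(n+1)$. There is an integer $e\geq1$ with the following properties.
\begin{enumerate}
\item If $\Fr$ is semisimple on the cohomology of all smooth projective $k$-varieties, then $e=1$.
\item The operator $(\Fr-1)^e$ kills the generalized $1$-eigenspace of $V^I$.
\item Let $\mcU$ be a smooth $\mcO_K$-scheme with special fiber $U$, and let $\pi\colon H^{2m}(U)(m)\to J_s$ be $\Fr$-equivariant, with $s\geq e$. Let $z\in K_1(Y\times\mcU_K)^{(n+m+1)}_\Lambda$ be geometrically trivial. Let $y\in H^1(K,V\otimes J_s)$ be the image of $\reg(z)$ under the K\"unneth projection followed by $\pi\circ\spe$. If $y$ is unramified, then $y=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $M\in\DA(K)$ be the cohomological motive of $Y$, twisted by $(n+1)[2n]$, so that $H^0(RM)=V$. Let $i$ and $j$ be the inclusions of the closed and generic points of $\Spec\mcO_K$, and put $C=i^*j_*M\in\DA(k)$. Then $RC=R\Gamma(I,RM)$. Since $I$ has $\ell$-cohomological dimension one, there are exact sequences
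\begin{equation}\label{eq:inertia}
0\to H^1(I,H^{a-1}(RM))\to H^a(RC)\to H^a(RM)^I\to0.
\end{equation}

Choose a morphism $C\to C'$ such that $C'$ has weights $\geq0$ and the fiber has weights $\leq-1$. Let $A$ and $A'$ be the generalized $1$-eigenspaces of $\Fr$ on $H^0(RC)$ and $H^0(RC')$. By (M3), the map $A\to A'$ is injective. We define $e$ to be the least positive integer such that $(\Fr-1)^e$ kills $A'$.

There is a morphism from a Chow motive to $C'$ whose cone has weights $\geq1$. By (M3), $A'$ is then a subquotient of the realization of this Chow motive, which proves (1). By \eqref{eq:inertia}, $V^I$ is a quotient of $H^0(RC)$, which proves (2).

We turn to (3). Let $f\colon\mcU\to\Spec\mcO_K$ be the structure map, with fibers $f_K$ and $f_k$. We view $z$ as a $\Lambda$-linear combination of morphisms
\[
1\to f_K^*M(m)[2m+1]\qquad\text{in }\DA(\mcU_K).
\]
By adjunction and smooth base change, it corresponds to a morphism $1\to f^*j_*M(m)[2m+1]$ over $\mcU$. Restricting to $U$, we get a morphism $z_k\colon1\to f_k^*C(m)[2m+1]$. Its composite with the map to $f_k^*C'(m)[2m+1]$ is zero by (M2), since the source has weight $0$ and the target has weights $\geq1$.

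The realization of $z_k$ lies in $H^1(k,RC\otimes R\Gamma(U_{\bar k},\Lambda)(m)[2m])$. As $G_k$ has cohomological dimension one, the complex $R\Gamma(U_{\bar k},\Lambda)$ is the sum of its shifted cohomology groups. So $\pi$ lifts to a morphism $R\Gamma(U_{\bar k},\Lambda)(m)[2m]\to J_s$. Applying it, we obtain a class
\[
c\in H^1(k,RC\otimes J_s)=H^1(K,RM\otimes J_s)
\]
whose image in $H^1(k,RC'\otimes J_s)$ is zero.

By (M1), $c$ is the image of the \'etale class of $z$ under $\spe$ and the lift of $\pi$. By the functoriality of the Hochschild--Serre spectral sequence, the image of $c$ in $H^1(RM)\otimes J_s$ is zero, and the resulting class in $H^1(K,V\otimes J_s)$ is $y$. Since $y$ is unramified, \eqref{eq:inertia} with $a=1$ shows that $c$ maps to zero in $H^1(RC)\otimes J_s$. Thus $c$ lies in the subspace
\[
(H^0(RC)\otimes J_s)_{\Fr}\subset H^1(k,RC\otimes J_s).
\]
By Lemma~\ref{lem:jordan}, the map from this subspace to the corresponding subspace for $C'$ is the injection $A\to A'$. Hence $c=0$, and so $y=0$.
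\end{proof}

\begin{rmk}
The point is that $e$ does not depend on $\mcU$. The auxiliary variety needed to produce a long Jordan block may be very complicated, but it only enters the proof through the weight exactness of smooth pullback.
\end{rmk}

\section{The weight-monodromy conjecture and $K_1$}\label{sec:proof}
We now combine the previous sections. We first fix some terminology on local representations.

Let $W$ be a representation of $G_K$ on which $I$ acts unipotently and whose Frobenius eigenvalues are Weil numbers. We write $w(\alpha)$ for the weight of a Weil number $\alpha$, and we put $\nu(\alpha)=\alpha^2q^{-w(\alpha)}$. The Frobenius semisimplification of the Weil--Deligne representation of $W$ is a direct sum of \emph{blocks}. A block $B$ has Frobenius eigenvalues $\alpha,q\alpha,\dots,q^{s-1}\alpha$, and $N$ maps each eigenline isomorphically onto the previous one. We call $c(B)=w(\alpha)+s-1$ its \emph{center}. Then $W$ is quasi-pure of weight $i$ if and only if all its blocks have center $i$.

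By the Clebsch--Gordan formula, $B\otimes B$ has a one-dimensional direct summand. On it, $N=0$ and Frobenius acts by
\begin{equation}\label{eq:cg}
\alpha^2q^{s-1}=\nu(\alpha)\,q^{c(B)}.
\end{equation}

\begin{prop}\label{prop:inv}
Suppose that Conjecture~\ref{wmc} fails for some variety over a finite extension of $\Q_p$. Then there are a number field $F$, a place $v\mid p$, and a representation $\mcV_1$ of $G_F$ of adjoint type, such that $\mcV_1(1)$ has a nonzero vector fixed by $G_K$.
\end{prop}
\begin{proof}
Let $H^i(X)$ be a counterexample over $K$. By Chow's lemma and resolution of singularities, it is a direct summand of the cohomology of a smooth projective variety, so we may assume $X$ projective. Write $X$ as a fiber of a smooth projective family over a smooth base defined over a number field contained in $K$. The algebraic points are dense among the $K$-points of the base. The Galois representation of the fiber is locally constant, by \cite{Kis} or by \cite[Proposition 4.1]{BKV}. So we may assume that $X$ is defined over a number field $F$ with $F_v=K$. We enlarge $F$ so that the monodromy group of $H^i(X)$ is connected and $I$ acts unipotently.

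An extension of quasi-pure representations of weight $i$ is quasi-pure of weight $i$, by the five lemma. Hence some irreducible subquotient $W$ of the $G_F$-representation $H^i(X)$ is not quasi-pure of weight $i$ at $v$. By Lemma~\ref{lem:det}(1), the average of the centers of its blocks, weighted by dimension, is $i$. So $W$ has two blocks $B_1,B_2$ with $\delta=c(B_1)-c(B_2)\geq1$. Let $\alpha_1,\alpha_2$ be their eigenvalues of lowest weight.

We say that a number \emph{occurs} if, up to roots of unity and after enlarging $F$, it is a Frobenius eigenvalue on $\ker N$ in a representation of adjoint type. It is understood that the number is raised to the power $f$ when the residue field is extended by degree $f$. Products of numbers that occur also occur. We have three sources of such numbers.

First, we apply \eqref{eq:cg} to $B_1$ and dually to $B_2$. This shows that $\nu(\alpha_1)\nu(\alpha_2)^{-1}q^\delta$ occurs, in $\End(W)^{\otimes2}$.

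Second, $\nu(\alpha)^{\pm1}$ occurs for each Frobenius eigenvalue $\alpha$ on $H^i(X)$. Indeed, by \cite[Theorem 6.5]{dJ} and the weight spectral sequence \cite{RZ}, after a finite extension $\alpha$ is a power of $q$ times an eigenvalue on the cohomology of a smooth projective $k$-variety. By Lemma~\ref{lem:odd}, we get $\nu(\alpha)=\beta^2q^{-d}$ for an eigenvalue $\beta$ on some $P=P(Z)$, with $Z$ of odd dimension $d$. Let $W'$ be the representation given by Proposition~\ref{prop:lift}. Then $\End(W')\cong W'^{\otimes2}(d)$ contains the unramified $G_K$-representation $P^{\otimes2}(d)$. The latter is self-dual and has the eigenvalue $\beta^2q^{-d}$, so it also has the inverse eigenvalue.

Third, $q^{-1}$ occurs. Take an elliptic curve $E$ over $F$ with split multiplicative reduction at $v$. It has no complex multiplication, so $H^1(E)$ is irreducible on open subgroups \cite[Chapter IV]{Ser68}. The operator $N\in\End(H^1(E))$ is killed by the monodromy and has Frobenius eigenvalue $q^{-1}$.

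Since $\delta\geq1$, we conclude that $q$ occurs in some $\mcV_1$. We enlarge $F$ to remove the root of unity and to make $I$ act unipotently. An eigenvector in $\ker N$ is then a $G_K$-invariant vector of $\mcV_1(1)$.
\end{proof}

\begin{thm}\label{thm:main}
Suppose that Conjecture~\ref{wmc} fails for some variety over a finite extension of $\Q_p$. Then there are a number field $F$, a place $v\mid p$, a smooth projective variety $Y'$ over $F$, an integer $n'$, and a class $y\in H^1(F,H^{2n'}(Y')(n'+1))$ such that
\begin{enumerate}
\item $y$ is unramified at almost all places and zero at all places above $\ell$;
\item the restriction of $y$ to $K=F_v$ is not the regulator of a geometrically trivial element of $K_1(Y'_K)^{(n'+1)}_\Lambda$.
\end{enumerate}
In particular, Conjecture~\ref{bk} implies Conjecture~\ref{wmc}.
\end{thm}
\begin{proof}
Let $\mcV_1$ be as in Proposition~\ref{prop:inv}, and let $\beta\in\mcV_1(1)$ be a nonzero $G_K$-invariant vector. By Proposition~\ref{prop:embed} we may assume that $\mcV_1(1)\subset V=H^{2n}(Y)(n+1)$, with $Y$ smooth and projective over $F$. These data persist when we enlarge $F$.

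Assume first that Frobenius is semisimple on the cohomology of all smooth projective varieties over finite fields of characteristic $p$. Then $e=1$ in Proposition~\ref{prop:obs}. By part (2) of that proposition, the unramified class defined by $\beta$ is nonzero in $H^1(K,V)$. By Proposition~\ref{prop:glob} it is the restriction of a global class satisfying (1). By part (3), applied with $\mcU=\Spec\mcO_K$, $m=0$ and $s=1$, it is not a regulator. This proves the theorem in this case.

Assume now that semisimplicity fails. By Lemma~\ref{lem:odd}, it fails on some $P=P(Z)$ with $Z$ of odd dimension $d$, and it continues to fail over every finite extension. Let $X'$, $W$, $\mcU$, $g_0$, $g_1$ and $\sigma$ be as in Proposition~\ref{prop:lift}. We enlarge $F$ so that $\mcV_1\otimes\End(W)$ is of adjoint type. From now on $F$ is fixed, and we let $e$ be the integer attached to $Y_K$ and $n$ by Proposition~\ref{prop:obs}.

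Since $P$ has a Jordan block of size at least two, the space
\[
P^{\otimes2r}(dr)\cong(P\otimes P^\vee)^{\otimes r}
\]
has a unipotent Jordan block of size at least $2r+1$. We fix $r$ so that it has a direct summand $J_s$ with $s\geq e$. We put
\[
m=dr,\qquad Y'=Y\times X'^{\,2r},\qquad n'=n+m,\qquad\mcV=\mcV_1\otimes W^{\otimes2r}(m).
\]
Then $\mcV\cong\mcV_1\otimes\End(W)^{\otimes r}$ is of adjoint type, and $\mcV(1)\subset H^{2n'}(Y')(n'+1)$.

The vector $\beta\otimes\sigma^{\otimes2r}(j_s)$ lies in $\mcV(1)^I$, so it defines an unramified class in $H^1(K,\mcV(1))$. By Proposition~\ref{prop:glob}, this class is the restriction of a global class whose image $y$ in $H^1(F,H^{2n'}(Y')(n'+1))$ satisfies (1).

Suppose that $y|_K=\reg(z')$ for a geometrically trivial $z'\in K_1(Y'_K)^{(n'+1)}_\Lambda$. For $\epsilon\in\{0,1\}^{2r}$, put
\[
g_\epsilon=\mathrm{id}_Y\times g_{\epsilon_1}\times\cdots\times g_{\epsilon_{2r}}\colon Y_K\times\mcU_K^{2r}\to Y'_K,
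\qquad
z=\sum_\epsilon(-1)^{\epsilon_1+\cdots+\epsilon_{2r}}g_\epsilon^*z'.
\]
We apply Proposition~\ref{prop:obs}(3) to $z$, to the smooth $\mcO_K$-scheme $\mcU^{2r}$, and to the map
\[
H^{2m}(U^{2r})(m)\to H^d(U)^{\otimes2r}(m)\xrightarrow{\pi^{\otimes2r}}P^{\otimes2r}(m)\to J_s.
\]
By Proposition~\ref{prop:lift}(3), the image of $\reg(z)$ in $H^1(K,V\otimes J_s)$ is the unramified class defined by $\beta\otimes j_s$. So this class is zero. On the other hand, it is nonzero by Proposition~\ref{prop:obs}(2) and Lemma~\ref{lem:jordan} applied to $V^I$. This contradiction proves (2).

Finally, $y$ lies in $H^1_g$ by (1), and by (2) it is not the regulator of an element of $K_1(Y')^{(n'+1)}_\Lambda$. So Conjecture~\ref{bk} fails for $Y'$.
\end{proof}

\begin{rmk}
The proof of Proposition~\ref{prop:inv} only uses that some irreducible subquotient of the global representation $H^i(X)$ is not quasi-pure at $v$. Its conclusion, together with Proposition~\ref{prop:embed}, contradicts Conjecture~\ref{wmc} for $Y$, since in a quasi-pure representation of weight $-2$ the weights on $\ker N$ are at most $-2$. Hence Conjecture~\ref{wmc} for all varieties implies the quasi-purity of all global subquotients of their cohomology, without any semisimplicity assumption. The same is therefore true of Conjecture~\ref{bk}.
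\end{rmk}

\end{document}
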